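\documentclass[11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\bL}{\mathbf L}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fb}{\mathfrak b}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Fr}{\operatorname{Frob}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ord}{\operatorname{ord}}

\title[The Bloch--Kato formula for standard $L$-functions]{Siegel Eisenstein series of large genus and the Bloch--Kato formula for standard $L$-functions}
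\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a Siegel cusp eigenform of level one, arbitrary genus $n$ and weight $k>(n+1)(n+2)$, ordinary at a prime $p$. For non-quadratic Dirichlet characters $\chi$, and under hypotheses on $p$ and on the residual Galois representation, we prove that the valuation of the standard $L$-value $L(k-n,F,\chi)$, divided by the canonical period, equals the length of the associated Bloch--Kato Selmer group. No Euler system is used. Both inequalities come from pullbacks of Siegel Eisenstein series. The period is controlled by showing that these pullbacks become non-zero modulo $p$ when the genus is large.
\end{abstract}

\maketitle

\section{Introduction}

Let $\chi$ be a primitive Dirichlet character of conductor $M>1$, and let $k\ge3$ satisfy $\chi(-1)=(-1)^k$. Let $K/\Q_p$ be a sufficiently large finite extension, with ring of integers $\cO$ and uniformizer $\varpi$, and let $\epsilon$ be the $p$-adic cyclotomic character. The number $L(1-k,\chi^{-1})/2$ is the constant term of an Eisenstein series of genus one. Congruences between such series and cusp forms lead to the following theorem.

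\begin{fact}[Mazur--Wiles \cite{MW}]
{\it If $p\nmid 2M\varphi(M)$ and $\chi(p)\ne1$, then}
\[
\ord_\varpi L(1-k,\chi^{-1})=\operatorname{length}_{\cO}H^1_f\bigl(\Q,(K/\cO)(\chi\epsilon^{1-k})\bigr).
\]
\end{fact}

Our purpose is to prove the corresponding formula for Siegel modular forms of every genus $n\ge1$, of which Fact 1.1 is the case $n=0$. Let $F\in S_k(\Sp(2n,\Z))$ be a Hecke eigenform with Satake parameters $\alpha_{l,1},\dots,\alpha_{l,n}$. Let $\rho:G_\Q\to{\rm GL}(2n+1,\cO)$ be its standard Galois representation, so that $\rho(\Fr_l)$ has eigenvalues $1,\alpha_{l,a}^{\pm1}$. Put
\[
L(s,F,\chi)=\prod_l\Bigl\{(1-\chi(l)l^{-s})\prod_{a=1}^n(1-\alpha_{l,a}\chi(l)l^{-s})(1-\alpha_{l,a}^{-1}\chi(l)l^{-s})\Bigr\}^{-1}.
\]
Scale $F$ so that its Fourier coefficients are real, lie in $\cO$, and are not all divisible by $\varpi$. The {\it canonical period} $\Omega_F$ is a generator of the $\cO$-module of Petersson products $\langle G,F\rangle$ with $G\in S_k(\Sp(2n,\Z);\cO)$. Thus it is $\langle F,F\rangle$ divided by the congruence number of $F$. With $\Gamma_{\mathbb C}(s)=2(2\pi)^{-s}\Gamma(s)$, put
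\[
L_{\rm alg}(F,\chi)=\Gamma_{\mathbb C}(k-n)\prod_{a=1}^n\Gamma_{\mathbb C}(2k-n-a)\cdot\frac{L(k-n,F,\chi)}{\Omega_F}.
\]

We call $F$ {\it ordinary} at $p$ if its Satake parameters can be chosen as $\alpha_{p,a}=u_ap^{a-k}$ with units $u_a$. In that case let $\delta_a$ be the reduction of the character of $G_{\Q_p}$ which is $\epsilon^{k-a}$ times the unramified character $\Fr_p\mapsto u_a^{-1}$.

We also need an integer $N_n$ depending only on $n$. By finite generation \cite[V.2]{FC}, there is $w>2n$, divisible by $4$, such that the integral forms of level one and weight $w$ generate those of all weights divisible by $w$. The theta series of even unimodular lattices of rank $2w$ span a subgroup of finite index in $M_w(\Sp(2n,\Z);\Z)$ by B\"ocherer \cite{Bo}. Let $N_n$ be this index. For instance, one can take $N_1=24$.

\begin{thm}\label{main}
Let $k>(n+1)(n+2)$, and suppose that $\chi^2$ is ramified at every prime dividing $M$. Assume that
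\begin{enumerate}
\item[(i)] $p$ does not divide $N_n\cdot\#\Sp(2n,\Z/M\Z)$;
\item[(ii)] $F$ is ordinary at $p$, and for all $a,b$ we have $\delta_a\delta_b\ne1$ and $\chi(p)\not\equiv\pm1,\,u_a^{\pm1}\pmod\varpi$;
\item[(iii)] the image of $\bar\rho$ contains a conjugate of the derived group $\Omega_{2n+1}(\mathbb F_p)$ of ${\rm SO}(2n+1,\mathbb F_p)$.
\end{enumerate}
Then the Selmer group below is finite, and
\[
\ord_\varpi L_{\rm alg}(F,\chi)=\operatorname{length}_{\cO}H^1_f\bigl(\Q,\ \rho\otimes\chi\epsilon^{n+1-k}\otimes K/\cO\bigr).
\]
\end{thm}

This is the $p$-part of the conjecture of Bloch and Kato \cite{BK} at the rightmost critical point, with the canonical period in place of the motivic one. We do not compare the two periods, and we do not treat trivial or quadratic $\chi$. The Galois representations we use rest on Arthur's classification \cite{Ar}.

For $n=1$, an exact formula at $s=0,1$ was obtained by Diamond--Flach--Guo \cite{DFG}. Lower bounds for Selmer groups were studied by Urban \cite{Ur} through Klingen Eisenstein series, and upper bounds for twists by Loeffler--Zerbes \cite{LZ} through an Euler system. For $n=2$, Zhang \cite{Zh} treated odd quadratic twists at $s=1$ by the theta correspondence. In arbitrary genus the $p$-adic $L$-functions are known \cite{BS,LR}, but we are not aware of a published exact formula. There are two obstacles. No Euler system is available, and Klingen Eisenstein series are not known to be non-zero modulo $p$.

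Let us describe how we avoid them. We start from the semi-ordinary $p$-stabilization of Siegel Eisenstein series of Kawamura \cite{Ka}, which is a $p$-adic limit of Eisenstein series of large weight. Such limits make sense in every genus, however large compared with $k$. Pairing the series of genus $n+m$ with $F$ gives a form of genus $m$, and for $m=n$ this form is $F$ times the $L$-value (\S\S2--3). In \S4 we prove that it is non-zero modulo $p$ for some large $m$. Descending from there by the Siegel operator, in the spirit of Rallis' tower property, shows that every factor of the $L$-value is accounted for by the Selmer group of one of finitely many twists (\S6). We do this over a ring of tamely ramified characters. The auxiliary primes are chosen in \S5 so that the determinant of the relevant Selmer complex is {\it irreducible}. One congruence in genus $n+1$ then forces this determinant to divide the $L$-value, and orders of vanishing leave room for no other factor (\S7).

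Eisenstein congruences in tame families occur in Wake \cite{Wa} and in OpenAI's announced proof of the $p$-converse theorem, as expounded by Burungale--Tian \cite{BT}. The latter also uses tame characters trivial at $p$, a choice of Frobenius elements that makes a Bockstein map injective, and a Fourier--Jacobi coefficient of bounded valuation. Our choice of primes builds on Mazur--Rubin \cite{MR}. We pass to the limit by an ultrafilter, as in Sweeting \cite{Sw}. The construction of extensions in \S6 is a variant of the method of Ribet and Wiles, in the form given by Bella\"iche--Chenevier \cite{BC}.

\begin{notation}
The hypotheses of Theorem \ref{main} are in force throughout. Note that (i) implies $p>2n+1$ and $p\nmid M\varphi(M)$. We fix an isomorphism $\mathbb C\simeq\mathbb C_p$. Let $W$ be the completed maximal unramified extension of $\cO$. Frobenius elements are arithmetic, $\chi(\Fr_l)=\chi(l)$, and $\epsilon$ has Hodge--Tate weight $1$. A bar denotes reduction modulo $\varpi$, and $\doteq$ denotes equality up to a unit.

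Put $G_N=\Sp(2N)$, and let $P_N$ be its Siegel parabolic subgroup. For a $W$-algebra $R$, a modular form over $R$ is an element of $M_\kappa(\Gamma;W)\otimes R$, where $\Gamma$ has level prime to $p$. We write $\fc(G)\subset R$ for the ideal generated by the Fourier coefficients of $G$. By the $q$-expansion principle \cite{FC}, it is unchanged when $G$ is translated by $G_N(\Q_l)$ with $l\neq p$. We abbreviate $S_\kappa=S_\kappa(\Sp(2n,\Z);W)$, and define a surjective Hecke eigenfunctional
\[
\lambda:S_k\to W,\qquad\lambda(G)=\langle G,F\rangle/\Omega_F .
\]
\end{notation}

\section{Siegel Eisenstein series and their pullbacks}

Let $\Sigma\not\ni p$ be a finite set of primes containing those dividing $M$. Let $\Delta$ be a quotient of $p$-power order of $\prod_{q\in\Sigma,\,q\nmid M}(\Z/q\Z)^\times$. Let $\Psi$ be the tautological character with values in $W[\Delta]^\times$, and put $\xi=\chi\Psi$. Analytic identities over $W[\Delta]$ are read one character of $\Delta$ at a time.

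Let $\kappa>N+1$ and $\kappa\equiv k\pmod2$. A {\it section} of weight $\kappa$ is a locally constant function $\Phi:G_N(\Q_\Sigma)\to W[\Delta]$ such that
\[
\Phi\left(\left[\begin{smallmatrix}a&*\\0&{}^ta^{-1}\end{smallmatrix}\right]g\right)=\xi(\det a)\,|\det a|^\kappa\,\Phi(g),
\]
where $\xi$ is regarded as an idele class character. Complete $\Phi$ by the spherical vectors outside $\Sigma$ and the vector of weight $\kappa$ at infinity. Put $\mathcal L(h,\eta)=(h-1)!\,(2\pi\sqrt{-1})^{-h}L^\Sigma(h,\eta)$. Let $E_\kappa(\Phi)$ be the holomorphic modular form attached to
\[
\mathcal L(\kappa,\xi)\prod_{i=1}^{[N/2]}\mathcal L(2\kappa-2i,\xi^2)\sum_{\gamma\in P_N(\Q)\backslash G_N(\Q)}\Phi(\gamma g).
\]
If $T>0$ is half-integral outside $\Sigma$, its $T$-th Fourier coefficient is $c\,{\rm Wh}_T(\Phi)A_\kappa(T)$ (cf. \cite{Sh} and \cite[\S2]{Ka}). Here $c$ is a product of powers of $2$ and $\sqrt{-1}$ with exponents affine in $\kappa$, ${\rm Wh}_T$ is the Whittaker integral at $\Sigma$, and
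\begin{equation}\label{coef}
A_\kappa(T)=(\det T)^{\kappa-\frac{N+1}2}\prod_{l\notin\Sigma}F_l(T;\xi(l)l^{-\kappa})\times
\begin{cases}\mathcal L(\kappa-N/2,\xi\chi_T)&N\text{ even},\\1&N\text{ odd}.\end{cases}
\end{equation}
The $F_l(T;X)\in1+X\Z[X]$ are the polynomials of the Siegel series, and $\chi_T$ is the quadratic character attached to $(-1)^{N/2}\det T$.

\begin{lem}\label{int}
{\rm(I)} The Siegel operator sends $E_\kappa(\Phi)$ to a $W[\Delta]$-multiple of $E_\kappa(\Phi|_{G_{N-1}})$.

{\rm(II)} $E_\kappa(\Phi)$ has coefficients in $W[\Delta]$. Suppose that $\kappa\equiv\kappa'\pmod{4(p-1)p^{j-1}}$ and $\kappa,\kappa'>N+j$. If sections $\Phi,\Phi'$ of these weights are congruent modulo an ideal containing $p^j$, then so are $E_\kappa(\Phi)$ and $E_{\kappa'}(\Phi')$.
\end{lem}

\begin{proof}
Taking the limit term by term gives (I), with multiplier $\mathcal L(2\kappa-N,\xi^2)$ or $1$ according as $N$ is even or odd. It remains to treat the values $\mathcal L$ and the coefficients with $T>0$.

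The integral ${\rm Wh}_T$ stabilizes on a compact set, so it is a finite sum with $p$-integral weights. If $\eta$ has modulus $f$ divisible by the primes of $\Sigma$, then
\[
\mathcal L(h,\eta)=\pm\tfrac12f^{-h}\sum_{a\in(\Z/f\Z)^\times}\eta(a)\,{\rm Li}_{1-h}(e^{2\pi\sqrt{-1}a/f}).
\]
The roots of unity $z$ in this sum do not have $p$-power order. Hence ${\rm Li}_{1-h}(z)=\int_{\Z_p}t^{h-1}d\mu_z$ for an integral measure $\mu_z$. If $\chi_T$ is ramified at $p$, the sum is also divisible by the quadratic Gauss sum at $p$. The remaining factor $p^{1/2-h}$ is then cancelled by the contribution of the fundamental discriminant to the power of $\det T$. By the functional equation of $F_p$ \cite{Kat}, the rest of the $p$-part of that power turns $F_p(T;\xi(p)p^{-\kappa})$ into $F_p(T;\xi(p)^{-1}p^{\kappa-N-1})$ times a unit independent of $\kappa$. Integrality and the congruences follow.
\end{proof}

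Now let $N=n+m$ with $m\ge n$, and embed $G_n\times G_m$ in $G_N$. The points of $P_N\backslash G_N$ are the Lagrangians in a sum $X_n\oplus X_m$ of symplectic spaces. Those meeting $X_n$ trivially form the open orbit. We call $\Phi$ {\it admissible} if it is invariant under $G_n(\Z_\Sigma)$ and supported over the open orbit at each place of $\Sigma$. Admissibility is preserved by $G_m(\Q_\Sigma)$ and, when $m>n$, by restriction to $G_{n+m-1}$.

The admissible sections at $v$ form the representation of $G_m(\Q_v)$ parabolically induced from
\[
(\xi|\cdot|^\kappa\circ\det)\otimes C_c\bigl(G_n(\Q_v)/G_n(\Z_v)\bigr)\quad\text{on }{\rm GL}(m-n)\times G_n .
\]
In particular, an admissible section over a quotient ring of $W[\Delta]$ lifts to $W[\Delta]$. If $m=n$, or if $\xi$ is unramified at $v$, let $\Phi^1_v$ be the $G_m(\Z_v)$-invariant section corresponding to the characteristic function of $G_n(\Z_v)$. When $m=n$, its translates span all admissible sections.

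At $l\mid M$ the support condition follows from the invariance. Indeed, if a Lagrangian meets $X_n$, its stabilizer in $G_n(\Z_l)$ acts on it with every determinant in $\Z_l^\times$, and $\bar\chi$ is ramified at $l$.

For admissible $\Phi$, let $\cK_\kappa(\Phi)$ be the pullback of $E_\kappa(\Phi)$ to $G_n\times G_m$. It has level one in the first variable. By Lemma \ref{int}\,(I) and the support condition, it is cuspidal in that variable. So we may apply functionals on $S_\kappa$ to it and obtain forms of genus $m$. The pullback formula gives the following.

\begin{fact}[cf. \cite{Bo,GPR,Sh}]\label{pull}
Let $F'$ be an eigenform of genus $n$, level one and weight $\kappa$.
\begin{enumerate}
\item[(I)] The $F'$-component of $\cK_\kappa(\Phi)$ is a Klingen Eisenstein series. Its Satake parameters at $l\notin\Sigma$ are those of $F'$ together with $\xi(l)l^{i-\kappa}$ for $n<i\le m$.
\item[(II)] Suppose that $\xi$ is unramified at $q\in\Sigma$ and $\Phi_q=\Phi_q^1$. Then this component equals the one formed with $\Sigma\smallsetminus\{q\}$, multiplied by
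\[
L_q(\kappa-n,F',\xi)^{-1}\prod_{i=n+1}^{[N/2]}(1-\xi(q)^2q^{2i-2\kappa}).
\]
\item[(III)] For $m=n$ and $\Phi^1=\otimes_{v\in\Sigma}\Phi^1_v$, we have $\lambda\cK_k(\Phi^1)=\bL\cdot F$. The element $\bL\in W[\Delta]$ takes at each character $\psi$ of $\Delta$ the value $L^\Sigma_{\rm alg}(F,\chi\psi)$, up to fixed powers of $2$ and $\sqrt{-1}$.
\end{enumerate}
\end{fact}

\section{Hecke operators at $p$ and the semi-ordinary limit}

On forms of genus $m$, weight $\kappa>m(m+1)$ and level prime to $p$, let $T_{p,i}$ be $p^{i(\kappa-m-1)}$ times the double coset of ${\rm diag}(p^{-1}1_i,1_{m-i},p1_i,1_{m-i})$, for $1\le i\le m$. Choose coset representatives in $P_m$. Those whose ${\rm GL}(m)$-part has determinant of extreme valuation give an integral operator $U_{p,i}$ on Fourier expansions, which depends $p$-adically continuously on the weight. The other representatives contribute multiples of $p^{\kappa-i(m+1)}$. Hence
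\begin{equation}\label{TU}
T_{p,i}\equiv U_{p,i}\pmod{p^{\kappa-m(m+1)}}.
\end{equation}
In level one, $U_{p,m}$ replaces the coefficient $a(T)$ by $a(p^2T)$.

\begin{fact}[\cite{Ar} and {\cite[Theorem 2.1.1]{BLGGT}}]\label{gal}
A cusp eigenform of genus $m$, weight $\kappa>m$ and level prime to $p$ has a standard Galois representation of dimension $2m+1$. It is crystalline at $p$, with Hodge--Tate weights $0,\pm(\kappa-1),\dots,\pm(\kappa-m)$ and Frobenius eigenvalues $1,\alpha_{p,i}^{\pm1}$.
\end{fact}

Comparing Newton and Hodge polygons shows that the form is ordinary if and only if all $T_{p,i}$ have unit eigenvalues. In that case $T_{p,i}\equiv u_1\cdots u_i$. The representation then has a $G_{\Q_p}$-stable subspace ${\rm Fil}^+$ of dimension $m$ carrying the positive weights, with residual characters $\delta_1,\dots,\delta_m$. We shall also use that $|\alpha_{l,i}^{\pm1}|\le l^m$, by unitarity.

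Let $\mathcal V$ be the module of $p$-adic cusp forms over $W$ of genus $n$, weight $k$ and tame level one. Let $\fm$ be the maximal ideal attached to $F$ in the algebra generated by the Hecke operators away from $p$ and the $T_{p,i}$. On $\mathcal V$ we let $T_{p,i}$ act as $U_{p,i}$.

\begin{fact}[cf. \cite{Hi,Pi,BPS}]\label{control}
The localization $\mathcal V_\fm$ is a direct summand of $\mathcal V$, free of finite rank, and the projection $(S_k)_\fm\to\mathcal V_\fm$ is an isomorphism.
\end{fact}

Indeed, ordinary $p$-adic cusp forms are overconvergent \cite[Appendice A]{Pi}, and are classical of Iwahori level when $k>n(n+1)/2$ \cite[Th\'eor\`eme 5.3.1]{BPS}. In our range of scalar weights, each of them is the stabilization of a unique form of level one. So the two ranks agree. By \eqref{TU} the projection is the identity modulo $\varpi$.

Through Fact \ref{control}, $\lambda$ defines a functional $\lambda^*:\mathcal V\to W$. It has the eigenvalues of $F$ away from $p$. Modulo $\varpi$ it agrees with $\lambda$ on $S_k$, and is an eigenfunctional of $U_{p,n}$ with non-zero eigenvalue.

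We say that $\kappa$ {\it approximates $k$ to order $j$} if $\kappa\equiv k\pmod{4(p-1)p^{j-1}}$ and $\kappa$ is large in terms of $j$ and the genera involved. Then $\lambda^*$ induces a map $S_\kappa\to W/p^j$, which factors through $(S_\kappa)_\fm$ by \eqref{TU}.

\begin{prop}\label{limit}
Suppose that $m=n$, that $\Psi(p)=1$, and that $\kappa$ approximates $k$ to order $j$. Then the ideal $\fc(\lambda^*\cK_\kappa(\Phi^1))$ of $(W/p^j)[\Delta]$ either equals $(\bL)$ or is contained in $(\varpi)$.
\end{prop}

\begin{proof}
By Lemma \ref{int}, the series $E_\kappa(\Phi^1)$ have a $p$-adic limit $E^*$ as $j\to\infty$, and $E^*\equiv E_k(\Phi^1)\pmod p$. The limit is obtained from $E_k(\Phi^1)$ by deleting the factors at $p$ of the Fourier coefficients. By the identity for Siegel series in \cite[Theorem 4.2 and (10)]{Ka}, which is local at $p$, the same deletion is effected by a polynomial in Atkin's operator at $p$. Thus $E^*$ is a classical Eisenstein series of weight $k$. It differs from $E_k(\Phi^1)$ only in its vector at $p$, which is fixed by $\Gamma_0(p)$ and depends only on $k$ and $\xi(p)=\chi(p)$.

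On $S_k(\Gamma_0(p))$, the functional $\lambda^*$ is the Petersson product with a form having the eigenvalues of $F$ away from $p$. Unfolding as in Fact \ref{pull}\,(III), we find that $\lambda^*$ sends the pullback of $E^*$ to $\bL\cdot F^\sharp$, where the form $F^\sharp$ does not depend on the character of $\Delta$. Its coefficient ideal is $(c\bL)$ for some $c\in W[1/p]$, and $\bL F^\sharp\equiv\bL F\pmod\varpi$.

If $c$ is a unit, the first alternative holds. If $c\in\varpi W$, the second holds. If $c\notin W$, then $\bL\equiv0\pmod\varpi$ because $c\bL$ is integral, and the congruence gives the second alternative again.
\end{proof}

\section{Two non-vanishing theorems}

In this section $\Delta$ is trivial. We begin with non-vanishing modulo $p$ in large genus.

\begin{thm}\label{large}
Let $\Sigma$ be the set of primes dividing $M$. There exist $m>n$, a weight $\kappa$ approximating $k$ to order $1$, and an admissible section $\Phi$ on $G_{n+m}$ such that $\lambda^*\cK_\kappa(\Phi)\not\equiv0\pmod\varpi$.
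\end{thm}

For $a\ge1$, let $Y_a$ be the ordinary locus in the minimal compactification of level $\Gamma(M^a)$ over $\overline{\mathbb F}_p$. It is affine and irreducible. Let $B_a$ be its coordinate ring, and let $B_0\subset B_1$ be the ring of invariants of $\Sp(2n,\Z/M\Z)$. We identify forms modulo $\varpi$ that differ by a power of the Hasse invariant. By ampleness and (i), $B_0$ consists of the reductions of the forms of level one whose weight is divisible by $4w(p-1)$.

\begin{lem}\label{module}
There is $g\in B_0$ with $\bar\lambda^*(g\bar F)\ne0$.
\end{lem}

\begin{proof}
We use the standard argument that a regular ring has no non-zero proper ideal compatible with its Cartier operator. Let $I\subset B_1$ be the ideal of the boundary, and put $\mathcal V_1=I\cdot H^0(Y_1,\omega^k)$. Extend $\bar\lambda^*$ to $\mathcal V_1$ by averaging, and put
\[
\mathcal N=\{s\in\mathcal V_1\mid\bar\lambda^*(B_1s)=0\}.
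\]
If the lemma fails, then $\bar F\in\mathcal N$.

Let $\phi$ be the square of the canonical lift of Frobenius. The operator $U=U_{p,n}$ is $p^{-n(n+1)}{\rm Tr}_\phi$. It satisfies $U(\phi^*(g)s)=gU(s)$ and $U\phi^*=1$. Since $\bar\lambda^*$ is an eigenfunctional, $U\mathcal N\subset\mathcal N$.

Away from the boundary $Y_1$ is smooth, and the Jacobian of $\phi$ is $p^{n(n+1)}$ times a unit. Hence $U^r$ generates $\Hom(\phi^r_*\omega^k,\omega^k)$ there. Suppose that all elements of $\mathcal N$ vanish at a point $x$ off the boundary. Then $U^r(g\bar F)$ vanishes at $x$ for all $g\in B_1$. So $\bar F$ vanishes to order at least $p^{2r}$ at $\phi^{-r}(x)$. This is impossible for large $r$, because the multiplicities of a divisor are bounded.

Thus $\mathcal V_1/\mathcal N$ is killed by a power of $I$. For any $s\in\mathcal V_1$ we then have $\phi^{r*}s\in\mathcal N$ for large $r$, and so $s=U^r\phi^{r*}s\in\mathcal N$. This contradicts $\bar\lambda^*\ne0$.
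\end{proof}

\begin{proof}[Proof of Theorem \ref{large}]
Let $2S$ be the Gram matrix of a sum of copies of $E_8$, of rank $\mu$ divisible by $8w(p-1)$. For a $W$-valued Schwartz function $\varphi$ on ${\rm Mat}_{\mu\times n}(\Q_\Sigma)$, put
\[
\theta(\varphi)=\sum_{x\in{\rm Mat}_{\mu\times n}(\Z[1/M])}\varphi(x)\,{\bf q}^{S[x]}.
\]
Let $\Theta\subset\bigcup_aB_a$ be the set of reductions of all these series. Even unimodular lattices of the same rank are isomorphic over $\Z[1/M]$, and $p\nmid N_n$. Hence $\Theta$ is a $B_0$-algebra.

The group $G_n(\Q_\Sigma)$ acts on $\Theta$ through the Weil representation. The kernel of this action is a normal subgroup. Consider the theta series of the coset of $(v/M^a,0,\dots,0)$, with $v$ a root and $a$ large. Its leading term shows that the kernel contains no factor $G_n(\Q_l)$ and no central element other than $\pm1$. So the kernel is $\{\pm1\}$. By Galois theory,
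\begin{equation}\label{field}
\Theta\otimes_{B_0}{\rm Frac}\,B_0=\textstyle\bigcup_a{\rm Frac}\,B_a .
\end{equation}

Choose $n'>n$ with $n'\equiv1\pmod8$. Let $2T^0$ be the Gram matrix of the sum of $A_1$ and copies of $E_8$, of rank $n'$. Write $T_{11}$ for the upper left block of size $n$ of a matrix $T$, and $T_{22}$ for the complementary diagonal block. By Fourier inversion, every $W$-valued Schwartz function of $T$ has the form ${\rm Wh}_T(\Phi)$ for a section $\Phi$ supported in the big cell. Let $\alpha$ be the characteristic function of a small neighbourhood of $T^0$, and let $\kappa'$ approximate $k$ to order $1$. Then
\[
f=\sum_{T',\ T'_{22}=T^0_{22}}\alpha(T')A_{\kappa'}(T')\,{\bf q}^{T'_{11}}
\]
is a modular form of genus $n$ and weight $\kappa'$, whose level is a power of $M$. Its coefficient at $T^0_{11}$ is $A_{\kappa'}(T^0)$, which is a unit by \eqref{coef}. So $\bar f\neq0$.

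Apply \eqref{field} to $\bar F/\bar f$. We obtain $g_0\in B_0\smallsetminus\{0\}$ with $B_0g_0\bar F\subset\Theta\bar f$. The proof of Lemma \ref{module} applies to any non-zero cusp form of level one, and in particular to $g_0\bar F$. Hence there is $\varphi$ such that the reduction of $\theta(\varphi)f$ has level one and is not killed by $\bar\lambda^*$.

Put $m=n'-n+\mu$ and $\kappa=\kappa'+\mu/2$. By completing the square, the matrices $T$ of size $n+m$ with $T_{22}=T^0_{22}\perp S$ correspond to the pairs $(T',x)$ above. Under this correspondence $T_{11}=T'_{11}+S[x]$, and $T\simeq T'\perp S$ over $\Z[1/M]$. Since $S$ is a sum of hyperbolic planes over each $\Z_l$, we have $F_l(T'\perp S;X)=F_l(T';l^{\mu/2}X)$. Hence $A_\kappa(T)$ is $A_{\kappa'}(T')$ times a fixed power of $2$.

Choose $\Phi$ supported in the big cell, with ${\rm Wh}_T(\Phi)=\varphi(x)\alpha(T')$ for these $T$. In the pullback of $E_\kappa(\Phi)$, the coefficient of index $T^0_{22}\perp S$ in the second variable is then a unit times $\theta(\varphi)f$. Finally average $\Phi$ over $G_n(\Z_\Sigma)$, which is possible by (i). This makes $\Phi$ admissible, and does not change that coefficient modulo $\varpi$.
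\end{proof}

In genus $n+1$ we need only non-vanishing in characteristic zero, but it must be uniform in the auxiliary primes.

\begin{prop}\label{FJ}
There exist a continuous representation $r:G_\Q\to{\rm GL}(2n,\overline{\Q}_p)$, a finite Galois extension $K_r/\Q$ of degree prime to $p$, and a constant $C$ with the following properties.
\begin{enumerate}
\item[(I)] Let $Q$ be a finite set of sufficiently large primes, and let $\Sigma=Q\cup\{l\mid M\}$. For some admissible $\Phi$ with $m=n+1$, the form $\lambda\cK_k(\Phi)$ has a coefficient of valuation at most
\[
C+\sum_{q\in Q}\ord_\varpi\det\bigl(1-\chi(q)q^{n-k}r(\Fr_q)\bigr).
\]
\item[(II)] Put $K_\infty=K_r(\mu_{Mp^\infty},p^{1/p^\infty})$. Then $\det(1-r)$ does not vanish identically on any non-empty open subset of $G_{K_\infty}$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $T$ with $a_F(T)\ne0$. Let $\theta=\sum_{x\in2^a\Z^n}{\bf q}^{x\,{}^tx}$, and let $P_T$ be the Poincar\'e series of weight $k-\frac12$ and of sufficiently high $2$-power level. Then $\langle F,\theta P_T\rangle$ is a non-zero multiple of
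\[
\sum_{x\in2^a\Z^n}a_F(T+x\,{}^tx)\det(T+x\,{}^tx)^{\frac{n+1}2-k}.
\]
The terms are $O(|x|^{n+1-k})$, so the sum is non-zero for large $a$. Hence $\langle F,\theta h\rangle\ne0$ for some cusp eigenform $h$ of weight $k-\frac12$ and $2$-power level.

By Gan--Ichino \cite[Theorem 1.1]{GI}, $h$ has an Arthur parameter. This parameter is obtained from a theta lift, so it has the infinitesimal character of $h$. Therefore $h$ has a semisimple Galois representation $r$ with $\det r=\epsilon^n$ and with distinct Hodge--Tate weights $k-a$ and $1+a-k$, for $1\le a\le n$. The eigenvalues of $r(\Fr_q)$ are $q^{1/2}\beta_{q,a}^{\pm1}$, where the $\beta_{q,a}$ are the Satake parameters of $h$.

(I) By Ikeda \cite{Ik}, the Fourier--Jacobi coefficient of index one of a Siegel Eisenstein series on $G_{2n+1}$ is a sum of products of theta functions with Siegel Eisenstein series on the metaplectic cover of $G_{2n}$. It is computed place by place, by a surjective map that sends a section to a tensor product of Schwartz functions and metaplectic sections. Pull this coefficient back, pair it with $F$ in the first variable, and pair it with a theta function times the conjugate of $h$ in the second. The second pairing is the doubling integral of $h$ \cite{GPR,Li}.

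Fix sections at the primes dividing $2M$ that produce the theta series $\theta$, and for which the local doubling integrals reproduce $h$. We may average them over $G_n(\Z_l)$.

At $q\in Q$ we proceed as follows. Let $v$ be the isotropic vector fixed by the Jacobi group. Take the spherical section, cut off to those Lagrangians $L$ whose reduction $\bar L$ modulo $q$ satisfies two conditions: $\bar L\not\subset v^\perp$, and the image of $\bar L\cap v^\perp$ in $v^\perp/v$ meets $X_n$ trivially. This section is $W$-valued and admissible. Ikeda's map sends it to the characteristic function of the standard lattice, tensored with the metaplectic analogue of $\Phi_q^1$. The local doubling integral of the latter is $1$.

The pairing therefore equals
\[
c_0\prod_{q\in Q}L_q(k-n-\tfrac12,h,\chi)^{-1}=c_0\prod_{q\in Q}\det\bigl(1-\chi(q)q^{n-k}r(\Fr_q)\bigr).
\]
Here $c_0$ is independent of $Q$. It is non-zero because $\langle F,\theta h\rangle\neq0$ and the Euler product converges absolutely. The Fourier--Jacobi coefficient is unramified at $Q$, so it lies in a finite-dimensional space independent of $Q$. Thus one of its Fourier coefficients satisfies the stated bound.

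If $M$ is odd, we must still replace the section at $2$ by the spherical one. The representation induced from $\chi|\cdot|^{k-n-1}$ and the component of $F$ at $2$ is irreducible, since $k-n-1>n+1$. So our Klingen Eisenstein series is a fixed linear combination of translates of the one that is spherical at $2$. This changes only $C$.

(II) Let $H$ be the Zariski closure of $r(G_\Q)$, and let $A$ be a maximal torus of $H^\circ$. By Sen's theorem, $H^\circ$ contains the Hodge--Tate cocharacter, so $A$ has $2n$ distinct weights. The normal subgroup $H^\circ Z_H(A)$ therefore has index dividing $(2n)!$. Let $K_r$ be the field it defines.

The closure of $r(G_{K_\infty})$ has identity component $H^1=(\ker\det)^\circ$. Indeed, the identity component of the quotient of $H$ by this closure is solvable and reductive, and so it is a torus whose characters are powers of $\epsilon$. Consequently the closure of the image of any non-empty open subset of $G_{K_\infty}$ contains a coset $zA^1$, where $z\in Z_H(A)$ and $A^1=(A\cap H^1)^\circ$.

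If $\det(1-r)$ vanishes on $zA^1$, then some weight is trivial on $A^1$, and so is a rational power of the determinant. Every $r(\Fr_l)$ lying in $H^\circ$ then has an eigenvalue of absolute value $l^b$, where $b$ is a Hodge--Tate weight of $r$. Since $|b-\frac12|>n$, this contradicts the unitarity bound $|\beta_{l,a}^{\pm1}|\le l^n$.
\end{proof}

\section{Selmer groups and the choice of auxiliary primes}

Fix $m$ as in Theorem \ref{large}. For $n<i\le m$ put $\nu_i=\xi^{-1}\epsilon^{k-i}$. Let $\mathfrak M$ be the finite list of modules
\[
\Hom(\nu_i,\rho)=\rho\otimes\xi\epsilon^{i-k},\qquad\Hom(\nu_i,\nu_{i'}^{-1})=\xi^2\epsilon^{i+i'-2k}\qquad(n<i,i'\le m).
\]
Those of the first kind inherit ${\rm Fil}^+$ from $\rho$. For those of the second kind we put ${\rm Fil}^+=0$. We single out
\[
\cM_0=\Hom(\nu_{n+1},\rho),\qquad\cM_1=\Hom(\nu_{n+1},\nu_{n+1}^{-1}).
\]
Each residual module $\overline\cM$ is absolutely irreducible. It has no local cohomology at $l\mid M$. By (ii), none of its constituents at $p$ is trivial or cyclotomic.

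Let $C(\cM)$ be the Selmer complex \cite{Ne} with local condition ${\rm Fil}^+$ at $p$ and no condition at $\Sigma$. It commutes with base change, and is represented by finite free modules in degrees $1$ and $2$. For every module $Y$ over the coefficient ring,
\[
H^1(C(\cM)\otimes Y)=\ker\bigl(H^1(G_{\Q,\Sigma\cup\{p\}},\cM\otimes Y)\to H^1(\Q_p,(\cM/{\rm Fil}^+)\otimes Y)\bigr).
\]
When $\Delta$ is trivial and $\Sigma=\{l\mid M\}$, the group $H^1(C(\cM_0)\otimes K/\cO)$ is the Selmer group of Theorem \ref{main}. Indeed, ${\rm Fil}^+\cM_0$ carries exactly the positive weights, and the local $H^0$ and $H^2$ vanish.

The rank of $C(\cM)$ in degree $1$ minus its rank in degree $2$ is $\dim{\rm Fil}^+\overline\cM-\dim H^0(\mathbb R,\overline\cM)$. Complex conjugation has trace $(-1)^n$ on $\rho$ by \cite{Ta}. So this difference is always $0$ or $-1$. It is $0$ for $\cM_0$ and $-1$ for $\cM_1$.

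Fix $j\ge1$. Call a prime $q$ {\it special} if $q\equiv1\pmod{Mp^j}$, if $p$ is a $p^j$-th power modulo $q$, and if $1$ is a simple eigenvalue of $\bar\rho(\Fr_q)$. Choose a generator $\tau_q$ of tame inertia and a Frobenius lift $\phi_q$. For each $\cM\in\mathfrak M$, the space $H^1(\Q_q,\overline\cM)$ has dimension $2$, with coordinates $c(\tau_q)$ and $c(\phi_q)$. The same holds for the Tate dual $\overline\cM{}^*$. From now on, {\it bounded} means bounded independently of $j$.

\begin{lem}\label{cheb}
Given at most four non-zero classes in the groups $H^1(\Q,\overline\cM)$ and $H^1(\Q,\overline\cM{}^*)$, there are infinitely many special primes $q$ at which all of them are non-zero and for which $\ord_\varpi\det(1-r(\Fr_q))$ is at most a constant independent of $j$ and of the classes.
\end{lem}

\begin{proof}
The group $\Omega_{2n+1}(\mathbb F_p)$ is perfect and is generated by $p$-elements, so it lies in $\bar\rho(G_{K_\infty})$. Choose $\sigma\in G_{K_\infty}$ such that $\bar\rho(\sigma)$ has eigenvalues $4$ and $4^{-1}$, each $n$ times, and $1$.

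Let $L=K_\infty(\bar\rho)$. Then $H^1({\rm Gal}(L/\Q),\overline\cM)=0$, and likewise for the duals. To see this, we may omit $K_r$, whose degree is prime to $p$. The group ${\rm Gal}(\Q(\mu_M)/\Q)$ is then a central direct factor, and it acts by a non-trivial character.

Hence each class restricts on $G_L$ to a homomorphism whose image spans the module. The elements $g\in G_L$ for which the class vanishes at $\sigma g$ modulo $\sigma-1$ thus lie in one coset of a subgroup of index at least $p\ge5$. Four such cosets cannot cover $G_L$. So the suitable elements $\sigma g$ contain a coset of an open subgroup of bounded index.

The compact $p$-adic Lie group $r(G_L)$ has only finitely many subgroups of bounded index. By Proposition \ref{FJ}\,(II), each of the resulting finitely many cosets contains an element with $\det(1-r)\ne0$. Now apply Chebotarev's theorem.
\end{proof}

Let $Q=\{q_1,\dots,q_t\}$ be a set of special primes. By Chebotarev's theorem we can choose further primes $Q'=\{q'_1,\dots,q'_t\}$ such that
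\begin{itemize}
\item $q'_a\equiv1\pmod{p^j}$, and $p$ is a $p^j$-th power modulo $q'_a$;
\item $\bar\rho(\Fr_{q'_a})=1$ and $\chi(q'_a)^2\ne1$;
\item $q_b$ is a $p$-th power modulo $q'_a$ if and only if $a\ne b$.
\end{itemize}
Put $\Sigma=\{l\mid M\}\cup Q\cup Q'$ and $\Delta=\prod_{q\in Q\cup Q'}(\Z/q\Z)^\times\otimes\Z/p^j\Z$. Then $\Psi(p)=1$, and the modules in $\mathfrak M$ have no local cohomology at $Q'$. The elements $\tau_q,\phi_q$ with $q\in Q$ form a basis of $\Delta$. So
\[
x_q=\Psi(\tau_q)-1,\qquad y_q=\Psi(\phi_q)-1\qquad(q\in Q)
\]
are coordinates on the local ring $R=(W/p^j)[\Delta]$. We form $C(\cM)$ over $R$.

\begin{prop}\label{matrix}
For all large $j$, we can choose a non-empty set $Q$ of bounded size $t$, satisfying the bound of Lemma \ref{cheb}, with the following properties.
\begin{enumerate}
\item[(I)] Each $C(\cM)$ is represented by a matrix $R^s\to R^Q$, with $s\in\{t,t-1\}$, whose $q$-th row has entries in $(x_q,y_q)$. This matrix has a maximal minor $D_\cM$ whose term of degree $s$ modulo $\varpi$ is non-zero.
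\item[(II)] For $\cM_0$, this term is an irreducible polynomial over every extension of the residue field.
\end{enumerate}
\end{prop}

\begin{proof}
For a set $S$ of special primes, let $\Sel_S(\overline\cM)$ consist of the classes that satisfy the condition at $p$, have $c(\phi_q)=0$ for $q\in S$, and are unramified elsewhere. The dual Selmer group has dimension at least as large. If $\Sel_S(\overline\cM)\ne0$, adjoin to $S$ a prime at which one of its classes and one dual class are both non-zero. By global duality, this lowers both dimensions by one (cf. \cite[\S4.1]{MR}).

After boundedly many steps we obtain, for each $\cM$, a set $S(\cM)$ with $\Sel_{S(\cM)}(\overline\cM)=0$. Let $Q_1\ne\emptyset$ contain all these sets. Enlarge it so that no non-zero dual Selmer class is locally trivial at every prime of $Q_1$.

(I) Let $Q\supset Q_1$. By global duality, the map
\[
H^2(C(\cM))\to\bigoplus_{q\in Q}H^2(\Q_q,\cM)=\bigoplus_{q\in Q}R/(x_q,y_q)
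\]
is an isomorphism modulo the maximal ideal. To identify the local groups we have used that $1$ is an exact eigenvalue of $\rho(\Fr_q)$. We may therefore identify the degree $2$ term of a minimal complex with $R^Q$ so that this map is the natural one. The $q$-th row then has entries in $(x_q,y_q)$.

Modulo $\varpi$, the linear part of the matrix is the cup product with $\Psi$. Its $q$-th row is thus, up to a non-zero constant, the functional
\[
c\longmapsto x_q\,c(\phi_q)-y_q\,c(\tau_q)
\]
on the residual Selmer group relaxed at $Q$. Specialize $(x_q,y_q)$ to $(1,0)$ for $q\in S(\cM)$, and to $(0,1)$ otherwise. The kernel becomes $\Sel_{S(\cM)}(\overline\cM)=0$. So some maximal minor of the linear part is non-zero.

(II) Put $S=S(\cM_0)$. Both $\Sel_S(\overline\cM_0)$ and its dual vanish. Relaxing the condition at one prime $q\in Q_1$ therefore gives lines, spanned by classes $c_q$ and $c_q^*$. For each pair of primes in $Q_1$, adjoin a new prime at which their four classes are non-zero. Let $Q$ be the resulting set, and let $P$ be the determinant of the linear part.

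The polynomial $P$ is homogeneous of degree one in each pair $(x_q,y_q)$. So a factorization of $P$ partitions $Q$. It suffices to show that each new prime $q_0$ lies in the same part as each member $q$ of its pair.

Specialize all variables other than those of $q$ and $q_0$ as in (I). The specialized rows are independent. Their kernel is the two-dimensional space $H$ obtained from $\Sel_S(\overline\cM_0)$ by relaxing the conditions at $q$ and $q_0$. The map $H\to H^1(\Q_{q_0},\overline\cM_0)$ is injective, because $c_q$ is non-zero at $q_0$. The map $H\to H^1(\Q_q,\overline\cM_0)$ is injective as well. Indeed, reciprocity against $c_q^*$ shows that a class in its kernel is unramified at $q_0$, so that it lies in $\Sel_S(\overline\cM_0)=0$.

Hence $P$ specializes to a non-degenerate bilinear form in $(x_q,y_q)$ and $(x_{q_0},y_{q_0})$. Such a form is not a product of two linear forms.
\end{proof}

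By Cramer's rule,
\begin{equation}\label{kill}
D_\cM\cdot H^1(C(\cM)\otimes Y)=0\quad\text{for every $R$-module }Y.
\end{equation}

\section{Congruences with cusp forms}

Keep $\Sigma$ and $R$ as in Proposition \ref{matrix}. For $n<b\le m$, let $\cD_b$ be the product of the $D_\cM$ over the modules in $\mathfrak M$ with indices $i,i'\le b$. Put $u_i=\chi(p)$ for $i>n$.

\begin{prop}\label{ribet}
Let $G$ be a cusp form of genus $b$ over a quotient of $R$, with level supported in $\Sigma$ and weight $\kappa>b(b+1)$, where $\kappa\equiv k\pmod{(p-1)p^{j-1}}$. Suppose that, outside $\Sigma\cup\{p\}$, it is an eigenform with the Hecke eigenvalues of
\begin{equation}\label{eis}
\rho\oplus\bigoplus_{n<i\le b}(\nu_i\oplus\nu_i^{-1}).
\end{equation}
Suppose also that it is killed by a power of each $T_{p,i}-u_1\cdots u_i$. Then $\cD_b^c\,\fc(G)=0$ for a bounded integer $c$.
\end{prop}

\begin{proof}
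We may assume $G\ne0$. Put $A=R/{\rm Ann}\,\fc(G)$ and $\cD=\cD_b$. We must show that a bounded power of $\cD$ vanishes in $A$.

{\it Step 1: the Hecke algebra.} Multiply $G$ by a lift of a high power of the Hasse invariant that is congruent to $1$ modulo $p^j$. The sheaf of cusp forms on the minimal compactification commutes with base change \cite{LS}, and $\omega$ is ample. So the product comes from cusp forms over $W$ of some large weight $\kappa'$. Project it to the localization at the maximal ideal given by \eqref{eis} and the $u_1\cdots u_i$. By \eqref{TU}, this changes its coefficients only by elements of $\fm_R\fc(G)$. By Nakayama's lemma, the coefficient ideal is unchanged.

Let $\mathbb T$ be the reduced local $W$-algebra generated on this localization by the Hecke operators outside $\Sigma\cup\{p\}$. We have obtained a homomorphism $\mathbb T\to A$. Let $V_z$ run over the Galois representations of the eigenforms in the localization. Let $\cR$ be the image of $\mathbb T[G_\Q]$ in $\prod_z{\rm End}(V_z)$. Its elements satisfy characteristic polynomials of degree $d=2b+1$ over $\mathbb T$, which specialize over $A$ to those of \eqref{eis}.

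The image of $G_\Q$ in $\cR^\times$ is an extension of a fixed finite group by a pro-$p$ group. Since $\#\Sigma$ is bounded, it has a bounded number of topological generators. By Shirshov's theorem \cite{Ro}, $\cR$ has a bounded number of generators as a $\mathbb T$-module.

{\it Step 2: two idempotents.} By (ii), the characters $\delta_a$ and $\bar\nu_i$ of $G_{\Q_p}$ are distinct from $1$ and from all the $\delta_a^{-1}$ and $\bar\nu_i^{-1}$. So the image $\cR_p$ of $\mathbb T[G_{\Q_p}]$ contains an idempotent $e^+$ that selects them. By Fact \ref{gal}, $e^+V_z={\rm Fil}^+V_z$ for all $z$. Hence
\begin{equation}\label{local}
(1-e^+)\cR_pe^+=0 .
\end{equation}

Let $e\in\cR$ be an idempotent selecting the global constituents $\bar\nu_i$. These differ from $\bar\rho$ and from the $\bar\nu_i^{-1}$. We claim that $(1-e)\cR e$ is a faithful $\mathbb T$-module. Otherwise $eV_z$ is stable under $G_\Q$ for some $z$. By its residual characters it lies in ${\rm Fil}^+V_z$, so its Hodge--Tate weights are at least $\kappa'-b>b$. Its determinant then violates the bound $|\alpha_{l,i}^{\pm1}|\le l^b$.

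So the Fitting ideal of $(1-e)\cR e$ is zero. Put $\cR_A=\cR\otimes_{\mathbb T}A$. Fitting ideals commute with base change, and the number of generators is bounded. It therefore suffices to show that a bounded power of $\cD$ kills $(1-e)\cR_Ae$.

{\it Step 3: nilpotence.} For a summand $\tau$ of \eqref{eis}, let $\fb_\tau\subset\cR_A$ be the image of the kernel of $\tau$ on $A[G_\Q]$. By Step 1 these ideals have boundedly many generators over $A$, and so does their product. Every element $x$ of the product has characteristic polynomial $X^d$, so that $x^d=0$. By Levitzki's theorem \cite{Ro}, a finitely generated ring satisfying $x^d=0$ is nilpotent, of an index that depends only on $d$ and the number of generators. Hence some product of boundedly many of the ideals $\fb_\tau$ is zero.

{\it Step 4: extensions.} Put $P=\cR_Ae$, $P'=\cR_A(1-e)P$ and $X=P/P'$. By Step 3, it suffices to kill each $N=P'/\fb_\tau P'$ by a bounded power of $\cD$. If $\tau=\nu_i$, then $1-e\in\fb_\tau$, and $N=0$. Otherwise $N=\tau\otimes N_0$ for an $A$-module $N_0$, and $eN=0$. Consider the extension
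\[
0\to N\to P/\fb_\tau P'\to X\to0 .
\]
It is split over $A$ by $e$, so it defines a class $\gamma\in H^1(G_{\Q,\Sigma\cup\{p\}},\Hom_A(X,N))$. We have $e^+X=X$ and $e^+N={\rm Fil}^+N$. By \eqref{local}, the image of $\gamma$ in $H^1(\Q_p,\Hom_A(X,N/{\rm Fil}^+N))$ is zero.

By Step 3, $X$ has a filtration of bounded length with graded pieces of the form $\nu_i\otimes X_0$. Let $X'$ be its first step. Then $\Hom_A(X',N)=\cM\otimes\Hom_A(X_0,N_0)$ with $\cM=\Hom(\nu_i,\tau)$. By \eqref{kill}, $\cD\gamma$ restricts to zero on $X'$. No subquotient of these Hom-modules has $G_{\Q_p}$-invariants. Hence $\cD\gamma$ comes from a class for $X/X'$, and that class again satisfies the condition at $p$. By induction, $\cD^c\gamma=0$ for a bounded $c$.

This means that multiplication by $\cD^c$ on $N$ extends to an $\cR_A$-linear map $P/\fb_\tau P'\to N$. But $\Hom_{\cR_A}(P,N)=eN=0$. Therefore $\cD^cN=0$.
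\end{proof}

Let $\kappa$ approximate $k$ to order $j$. For $n\le b\le m$, let $I^*_b\subset R$ be the sum of the ideals $\fc(\lambda^*\cK_\kappa(\Phi))$ over all admissible $\Phi$ on $G_{n+b}$. For $b=n$ and $b=n+1$, define $I_b$ in the same way from $\lambda\cK_k(\Phi)$.

\begin{thm}\label{tower}
For a bounded integer $c$,
\[
(\cD_m)^c\,I^*_m\subset I^*_n\qquad\text{and}\qquad(D_{\cM_0}D_{\cM_1})^c\,I_{n+1}\subset I_n=(\bL).
\]
Moreover, either $I_n^*=(\bL)$ or $I_n^*\subset(\varpi)$.
\end{thm}

\begin{proof}
Apply Lemma \ref{int}\,(I) to all translates of an admissible $\Phi$ on $G_{n+b}$. It shows that $\lambda^*\cK_\kappa(\Phi)$ is cuspidal modulo $I^*_{b-1}$. By Fact \ref{pull}\,(I), each Hecke operator outside $\Sigma\cup\{p\}$ in the second variable acts on $\cK_\kappa(\Phi)$ as an integral Hecke operator in the first. So $\lambda^*\cK_\kappa(\Phi)$ has the eigenvalues of \eqref{eis}. The condition on the $T_{p,i}$ follows from the same fact, because $\lambda^*$ factors through $(S_\kappa)_\fm$.

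Proposition \ref{ribet} now gives $\cD_b^cI_b^*\subset I_{b-1}^*$. Iterating, we obtain the first inclusion. The second is proved in the same way in weight $k$, using $k>(n+1)(n+2)$. For $b=n$ the translates of $\Phi^1$ span all admissible sections. So the descriptions of $I_n$ and $I_n^*$ follow from Fact \ref{pull}\,(III) and Proposition \ref{limit}.
\end{proof}

\section{The Bloch--Kato formula}

We first record four properties of elements of $R$. Write $x=0$ for reduction modulo all the $x_q$, and $f(0)$ for the value of $f$ at the trivial character. When $x=0$, the character $\xi$ is unramified at $Q$. For $q\in Q$ we then have
\[
L_q(k-n,F,\xi)^{-1}\doteq y_q,\qquad1-\xi(q)^2q^{2i-2k}\doteq y_q .
\]
The corresponding factors at $Q'$ are units at the trivial character.

\begin{enumerate}
\item[(a)] By Fact \ref{pull}, $\bL\in(x_q,y_q)$ for each $q\in Q$. Moreover $\bL|_{x=0}=\bL^\flat\prod_qy_q$, with $\bL^\flat(0)\doteq L_{\rm alg}(F,\chi)$.

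\item[(b)] Let $\ell$ be the length of the Selmer group in Theorem \ref{main}, and put $\varpi^\infty=0$. Then $D_{\cM_0}|_{x=0}=D^\flat\prod_qy_q$, with $D^\flat(0)\doteq\varpi^\ell$. Indeed, when $x=0$, removing $q\in Q$ from $\Sigma$ changes $C(\cM_0)$ by the two-term complex given by $y_q$. At the trivial character, removing $Q'$ changes nothing.

\item[(c)] There is $C\in I_m^*$ such that $C|_{x=0}$ is a unit times a monomial in the $y_q$. To construct it, lift the section of Theorem \ref{large} at the primes dividing $M$. At $Q$ lift $\Phi^1_q$ from the quotient $x=0$, and at $Q'$ lift it from the trivial character. Then apply Fact \ref{pull}\,(II) and Lemma \ref{int}\,(II).

\item[(d)] There is $C'\in I_{n+1}$ such that $C'(0)$ has bounded valuation. Here we lift the section of Proposition \ref{FJ}\,(I), completed by $\Phi^1_q$ at $Q'$, and use the bound in Lemma \ref{cheb}.
\end{enumerate}

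\begin{proof}[Proof of Theorem \ref{main}]
Let $j\to\infty$ along a non-principal ultrafilter. We may assume that $t$ and $c$ are constant, and we number the primes of $Q$ from $1$ to $t$. Let $W^*$ be the inverse limit over $i$ of the ultrapowers of $W/\varpi^i$. It is a complete discrete valuation ring with uniformizer $\varpi$. Taking limits of coefficients defines a ring homomorphism from the product of the rings $R$ to the factorial ring
\[
\Lambda=W^*[[x_1,y_1,\dots,x_t,y_t]].
\]
We keep the same letters for the limits of our elements. Proposition \ref{matrix} and (a)--(c) remain valid in $\Lambda$, and (d) becomes $C'(0)\ne0$.

Since $\cD_m^cC\not\equiv0\pmod\varpi$, the second alternative in Theorem \ref{tower} is excluded. Hence
\begin{equation}\label{div}
\bL\mid\cD_m^c\,C\qquad\text{and}\qquad\bL\mid(D_{\cM_0}D_{\cM_1})^c\,C' .
\end{equation}

{\it Every non-unit factor of $\bL$ vanishes at the origin.} By \eqref{div}, it suffices to prove this for $C$ and for each $D_\cM$. A non-unit factor of $C$ restricts on $x=0$ to a unit times a non-constant monomial, by (c). Next, $D_\cM$ lies in $(x,y)^s$, while its reduction modulo $\varpi$ has order exactly $s$. The order at the origin is additive, and it can only increase under reduction. So each factor of $D_\cM$ has the same order as its reduction. For a non-unit, this order is positive.

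{\it The element $D_{\cM_0}$ divides $\bL$.} It is prime, by Proposition \ref{matrix}\,(II). Suppose that it does not divide $\bL$. By the preceding paragraph, $C'$ is prime to $\bL$. So \eqref{div} gives $\bL\mid D_{\cM_1}^c$. The minor $D_{\cM_1}$ omits some row $q$, so the lowest term of its reduction does not involve $x_q$ or $y_q$. The same then holds for the lowest term of $\overline\bL\ne0$. This contradicts $\bL\in(x_q,y_q)$.

Write $\bL=uD_{\cM_0}$. Restrict to $x=0$, cancel $\prod_qy_q$, and evaluate at the origin. By (a) and (b),
\[
L_{\rm alg}(F,\chi)\doteq u(0)\,\varpi^\ell .
\]
The left side is non-zero, because the Euler product converges absolutely at $k-n>n+1$. Hence $\ell$ is finite and $u(0)\ne0$. Since $u$ is a factor of $\bL$, it is a unit. Therefore $\ord_\varpi L_{\rm alg}(F,\chi)=\ell$.
\end{proof}

\begin{rem}
In particular, $\varpi$ divides $L_{\rm alg}(F,\chi)$ if and only if there is a non-split extension of $\bar\chi^{-1}\bar\epsilon^{\,k-n-1}$ by $\bar\rho$ which is unramified outside $Mp$ and whose quotient by ${\rm Fil}^+\bar\rho$ splits at $p$. This is the analogue in genus $n$ of the theorem of Herbrand and Ribet.
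\end{rem}

\end{document}
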